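# The ADE classification of exact Lagrangian fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Casals' conjecture that the exact Lagrangian fillings of a Legendrian link of type ADE are, up to Hamiltonian isotopy, in bijection with the seeds of the cluster algebra of the same type. In particular, the standard Legendrian $(2,n)$ torus link has exactly a Catalan number of fillings, and the trefoil has exactly five. The bijection also holds in affine type E. The main step shows that a filling splits off a saddle cobordism at a bigon of a positive braid exactly when the augmentation of the corresponding Reeb chord is a monomial.

## 1. Introduction

Give $\mathbb C^2$ the forms $\lambda=\frac12\sum(q_jdp_j-p_jdq_j)$ and $\omega=d\lambda$. A *filling* of an oriented Legendrian link $\Lambda\subset S^3$ is a properly embedded oriented Lagrangian surface $L\subset \mathbb C^2$ which equals the oriented cone over $\Lambda$ at infinity, and on which $\lambda$ has a compactly supported primitive. We assume nothing about Maslov classes or decomposability.

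Let $\mathrm{Fill}(\Lambda)$ be the set of fillings up to compactly supported Hamiltonian isotopy. Allowing primitives that are only locally constant at infinity, and exact isotopies fixed at infinity, gives the same set, because the constants can be adjusted far out in the ends.

Let $\beta$ be a positive braid word on $N$ strands containing every generator, and let $\Lambda_\beta$ be its rainbow closure. The augmentation variety $X(\beta)$ is a cluster variety. Each filling $L$ determines an open algebraic torus $T(L)\subset X(\beta)$, its *chart*. Write $\Delta$ for the half twist. An, Bae and Lee [ABL] studied the closures of the three-strand braids
$$\beta(a_1,a_2,a_3)=\Delta\,\sigma_1^{a_1-1}\sigma_2^{a_2-1}\sigma_1^{a_3-1}.$$
The triples $(1,k,n+1-k)$, $(2,2,n-2)$ and $(2,3,n-3)$ give the links of type $A_n$, $D_n$ and $E_n$. The triples $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$ give $\tilde E_6,\tilde E_7,\tilde E_8$.

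**Previous results.** Casals [C1, Conjecture 5.1] conjectured that an ADE link has exactly as many fillings as seeds. The lower bound is known: in type A by [EHK, Pan, STWZ], in type D by Hughes [Hu], and in types $ADE$ and $\tilde D\tilde E$ by [ABL]. Casals and Gao [CG] realized every seed for every positive braid. Gao, Shen and Weng [GSW] showed that positive braid links of infinite type have infinitely many fillings.

Among these links, the upper bound was known only for the unknot, by Eliashberg and Polterovich [EP], and for the Hopf link $A_1$, by Thompson [Th]. To our knowledge even finiteness was unknown for the trefoil. The survey [C2] of November 2026 still states the classification as a conjecture.

**Theorem 1.** *Let $\beta=\beta(a_1,a_2,a_3)$ with $\sum 1/a_i\ge1$. Then $L\mapsto T(L)$ is a bijection from $\mathrm{Fill}(\Lambda_\beta)$ to the set of cluster tori of $X(\beta)$. In particular, the exact numbers of fillings are:*

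| $A_n$ | $D_n$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| $\frac1{n+2}\binom{2n+2}{n+1}$ | $\frac{3n-2}{n}\binom{2n-2}{n-1}$ | $833$ | $4160$ | $25080$ |

The geometric input holds for all positive braids. A *square* in $\beta$ is a subword $\sigma_i^2$. Its bigon in the front contains a contractible Reeb chord $b$. Pinching $b$ gives a saddle cobordism from $\Lambda_{\beta'}$ to $\Lambda_\beta$, where $\beta'$ has $\sigma_i$ in place of the square.

**Theorem 2.** *A filling $L$ of $\Lambda_\beta$ is Hamiltonian isotopic to a filling of $\Lambda_{\beta'}$ followed by this saddle if and only if $T(L)\subset\{b\ne0\}$.*

Call a filling *Demazure* if it is built from the standard disc filling of an unknot by braid moves, cyclic rotations of the word, and saddles at squares.

**Corollary 3.** *For any $\beta$, a filling with the same chart as a Demazure filling is Hamiltonian isotopic to it.*

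We do not treat non-orientable fillings, type $\tilde D_n$, or all seeds of a general positive braid.

**Method.** We fill a sphere in $S^3$ by holomorphic discs in the complement of $L$, following Eliashberg [El]. The sphere is chosen so that the discs can degenerate in only one way. The degeneration gives a symplectic plane that meets $L$ in an arc. Each square produces two such planes, and both arcs appear in the augmentation of $b$. If that augmentation is a monomial, we can inflate along push-offs of both planes while keeping $L$ exact. This makes room for the saddle.

Straightening the ends of punctured curves, and controlling exactness by inflation [LM], are ideas used for Lagrangian tori in [DGI]. Section 3 uses the idea of valuative independence from [CMMM].

## 2. Known facts

Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$. We work over $\mathbb C$, with one base point on each strand.

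**(F1) The augmentation variety** ([GSW, SW]; for signs, [CN, CGGS]). The variety $X(\beta)$ parametrizes sequences of complete flags $B_0,\dots,B_\ell$ in $\mathbb C^N$. Here $B_0$ is standard, $B_{k-1}$ and $B_k$ differ exactly in the subspace of dimension $i_k$, and $B_\ell$ is transverse to the antistandard flag.

It is an affine open subset of $\mathbb C^\ell$, with the degree zero chords as coordinates. Its coordinate ring is an upper cluster algebra of full rank, and distinct seeds have distinct tori. Its quotient by the diagonal torus is the set of $GL_N$-orbits of cyclic flag sequences for the word $\beta\Delta^2$. Braid moves and rotations of $\beta$ are Legendrian isotopies. They induce isomorphisms of these varieties that cover the tautological identifications of cyclic flag sequences.

**(F2) Saddles** ([EHK, GSW, CN, CGGS]). For a square, $b\neq0$ exactly when the flags before and after the square are distinct. The saddle induces an isomorphism
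$$X(\beta')\times\mathbb C^*\cong\{b\ne0\}\subset X(\beta).$$
If $L$ is $L'$ followed by the saddle, this identifies $T(L')\times \mathbb C^*$ with $T(L)$.

**(F3) Charts.** The augmentation $\mathrm{aug}_L(b)$ is a Laurent polynomial with integer coefficients. It counts rigid holomorphic discs with boundary on $L$ and one positive puncture at $b$, by the relative homology class of the boundary. Since $\chi(L)=N-\ell$ [Ch], these polynomials define a map $(\mathbb C^*)^\ell\to X(\beta)$. Its image $T(L)$ is invariant under Hamiltonian isotopy and natural under Legendrian isotopy [EHK, CN].

For knots this map is injective, for any even Maslov number [GR, Proposition 2.6]; additional base points contribute the same torus factor to both sides. For a link, attach saddles that add crossings until the boundary is a knot. The map for the knot factors through the product of the original map with an identity map, so the original map is injective too. An injective morphism between smooth complex varieties of equal dimension is an open embedding. Thus $T(L)$ is an open torus.

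**(F4) Finite and affine type** ([FZ, GHKK, RS]). In these types, $\mathcal O(X(\beta))$ has a basis of theta functions that contains the cluster monomials. In any seed, with cluster variables $x_i$ and exchange ratios $\hat y_k$, the basis has the form
$$\vartheta_g=x^g\,(1+\text{a polynomial in the }\hat y_k\text{ without constant term}),\qquad g\in\mathbb Z^\ell .$$
The complement of the $g$-vector fan lies in a finite union of rational hyperplanes. Hence $\vartheta_g$ is a cluster monomial for all $g$ outside such a union. Dually, every real vector outside such a union can be moved into the positive orthant by tropical $Y$-mutations.

## 3. Open tori are cluster tori

**Proposition 4.** *If $X=X(\beta)$ has finite or affine type, then every open subset $T\cong(\mathbb C^*)^\ell$ of $X$ is a cluster torus.*

*Proof.* Let $t_1,\dots,t_\ell$ be coordinates on $T$. A vector $v\in\mathbb R^\ell$ with rationally independent entries defines a valuation by $v(\sum c_nt^n)=\min_{c_n\ne0}\langle v,n\rangle$.

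Take any seed. The form $\bigwedge d\log x_i$ is independent of the seed up to sign, and the cluster tori cover $X$ up to codimension two. So this form is regular and nowhere zero on $X$. Therefore $\det(t_j\partial_{t_j}\log x_i)$ is a unit $ct^n$ on $T$.

Every entry of this matrix has nonnegative valuation for every $v$, so $n=0$. Modulo terms of positive valuation, the matrix is the matrix of leading exponents of the $x_i$. That matrix is thus nonsingular, and the numbers $v(x_i)$ are rationally independent. By full rank, so are the $v(\hat y_k)$.

The numbers $v(\hat y_k)$ change by tropical $Y$-mutation when the seed is mutated. By (F4), they are all positive in some seed. In that seed $v(\vartheta_g)=\sum g_iv(x_i)$. Hence $v$ takes pairwise distinct values on the theta basis.

Now let $f=\sum c_g\vartheta_g\in\mathcal O(X)$ be a unit on $T$, that is, a monomial in the $t_j$. If $c_g\neq0$, then $v(\vartheta_g)\ge v(f)$ for every $v$. Applying this to $v$ and $-v$ shows that $\vartheta_g$ is proportional to $f$. So every such $f$ is a scalar multiple of a theta function.

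Since $X$ is factorial and $T$ is affine, $X\setminus T=\{f_1\cdots f_k=0\}$ with the $f_i$ irreducible. The $f_i$ and the units of $X$ generate the units of $T$. Consider the products $uf_1^{n_1}\cdots f_k^{n_k}$ with $u$ a unit of $X$ and all $n_i>0$. They are multiples of theta functions. In the seed just chosen their $g$-vectors are determined by $v$, so they are additive and generate a lattice of rank $\ell$. They therefore do not lie in a finite union of hyperplanes.

Hence one such product is a multiple of a cluster monomial. Its nonvanishing locus $T$ contains a cluster torus. An open inclusion of tori is a translate of an injective homomorphism, so it is an equality. ∎

## 4. Theorem 2 implies the other results

*Proof of Corollary 3.* Induct on the number of saddles. With no saddles the statement is [EP]. Otherwise, after a Legendrian isotopy, the Demazure filling is $L_0'$ followed by a saddle at $b$. A filling $L$ with the same chart has $T(L)\subset\{b\ne0\}$. By Theorem 2 it is some $L'$ followed by the same saddle. By (F2), $T(L')=T(L_0')$, so $L'$ is isotopic to $L'_0$. ∎

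*Proof of Theorem 1.* Every chart is a cluster torus, by (F3) and Proposition 4. By Corollary 3, it remains to show that every cluster torus $T$ is the chart of a Demazure filling. We induct on $a_1+a_2+a_3$.

For $(1,1,1)$ we have $\beta=\Delta$, which is equivalent to both $\sigma_2\sigma_1^2$ and $\sigma_1\sigma_2^2$. Pinching either square gives an unknot. The flag configurations are triples of flags in $\mathbb P^2$. One of the two resulting charts says that the three lines are not concurrent, and the other that the three points are not collinear. These charts are distinct, so they are the two cluster tori.

In general, write $\Delta=\sigma_1\sigma_2\sigma_1$ and
$$\beta\Delta^2=\Delta\sigma_1^{a_1-1}\,\Delta\sigma_1^{a_2-1}\,\Delta\sigma_1^{a_3-1}.$$
This cyclic word bounds the tripod graph of [ABL]. That graph has one hexavalent vertex, whose three $\sigma_1$-edges are the roots of trivalent trees with $a_i+1$ leaves. Its mutable cycles are the internal edges of the trees and the union of the three root edges.

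We use the following result of [ABL, §§4.2–4.4]; see [CW] for the identification of weave charts with cluster tori.

> After a power of the Coxeter isotopy, $T$ consists of the flag configurations that extend over a graph $\mathcal G$. Up to exchanging the two colours, $\mathcal G$ is obtained from the tripod by mutations that omit one cycle $\gamma$. These mutations take place separately in the pieces obtained by cutting along $\gamma$.

The Coxeter isotopy moves half twists along the word. The displayed word contains three half twists, so moving one of them, or one of the blocks $\sigma_1^{a_i-1}$, across the base point is a rotation of $\beta$. Thus (F1) applies.

If $\gamma$ is an internal edge, consider the subtree beyond it. Otherwise consider a whole tree with $a_i\ge2$. The mutations change this subtree only by flips. So $\mathcal G$ has two adjacent leaves attached to one vertex, on an arm with $a_i\ge2$. The flags on either side of this pair are separated by the third edge at that vertex. They are therefore distinct throughout $T$.

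These two letters lie in a subword $\Delta\sigma_1^{a_i-1}$ or $\sigma_1^{a_i-1}\Delta$, whose complement contains two half twists. So after a rotation they form a square of $\beta$. We have $T\subset\{b\ne0\}=X(\beta')\times\mathbb C^*$, and $\beta'$ is equivalent to the tripod braid with $a_i$ lowered by one.

The translates of $T$ under $\mathbb C^*$ are cluster tori by Proposition 4. There are only countably many cluster tori, so $T$ is invariant: $T=T'\times\mathbb C^*$. Here $T'$ is a connected level set of a unit on $T$, so it is a torus. By Proposition 4 and induction, $T'$ is the chart of a Demazure filling. Attaching the saddle realizes $T$. ∎

The rest of the paper proves Theorem 2. The "only if" direction is (F2).

## 5. A model for a square

Write $z_j=q_j+ip_j=\sqrt{2r_j}\,e^{i\theta_j}$, and set
$$r=\tfrac12(r_1+r_2),\quad \zeta=\theta_1+\theta_2,\quad x=\theta_1-\theta_2,\quad y=\frac{r_1-r_2}{r_1+r_2}.$$
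Then $\lambda=r(d\zeta+y\,dx)$. In $S^3$ put
$$\Lambda_0=\{y=0,\ \zeta=\pm\pi/2\},\qquad Q=\{q_1<0,\ q_2<0\},\qquad K=\{z_2=0\}.$$
The link $\Lambda_0$ is the Hopf link whose cone consists of the graphs of $\pm d(q_1q_2)$. The region $|\zeta|\le\pi/2$, $|x|\le\pi$ misses $Q$.

A function $\Phi(r,x)$ *generates* the two-sheeted Lagrangian
$$\zeta=\pm\partial_r\Phi,\qquad ry=\mp\partial_x\Phi ,$$
on which $\lambda=d(r\zeta\mp\Phi)$. The sheets are disjoint where $0<\partial_r\Phi<\pi$. They are conical, with zero primitive, where $\Phi=rh(x)$. If $\Phi$ is a positive function times $k^{3/2}$, defined on $\{k\geq0\}$, and $0$ is a regular value of $k$, then the sheets join smoothly along $k=0$.

A *profile* is an even function $h:[-\pi,\pi]\to[0,\pi/2]$ that is nondecreasing in $|x|$, equals $\pi/2$ near $\pm\pi$, and has $|h'|\le3/4$. Suppose $\Lambda$ agrees with $\Lambda_0$ outside a compact subset of $Q$. Let $\Lambda_h$ be obtained by replacing its two strands over $|x|\le\pi$ by $\zeta=\pm h(x)$, $y=\mp h'(x)$.

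The path $h_s=(1-s)\pi/2+sh$ contracts the chord
$$c=\{x=y=0,\ |\zeta|\le\pi/2\}.$$
Its Lagrangian trace is generated by $rh_{s(r)}(x)$, with $s$ increasing slowly in $\log r$.

Let $\mu(x)$ be an even bump function with maximum $\mu(0)=2$ and $\mu'\ne0$ where $0<\mu<2$. Let $m(r)$ equal $1$ for $r\le1$ and $0$ for $r\ge2$, with $m'<0$ in between. If $h>0$ is small enough on the support of $\mu$, then
$$\Phi=rh(x)\big(1-\mu(x)m(r)\big)^{3/2}\tag{1}$$
generates the standard saddle at the contracted chord. The choices form a connected family, so they do not affect which fillings factor through the saddle.

Fix a profile $h^*$ with $h^*=x^2$ near $0$, convex on $[0,2\pi/3]$, concave on $[\pi/2,\pi]$, and with $h^*(2\pi/3)\ge\pi/3$. A suitable smoothing of $\min(2|x|/3,\pi/2)$ will do.

**Lemma 5.** *Given a square in $\beta$, a contact isotopy carries $\Lambda_\beta$ to a link $\Lambda$ that agrees with $\Lambda_0$ outside a compact subset of $Q$. The contraction of $b$ becomes the path $\Lambda_{h^*_s}$, and the saddle at $b$ becomes (1).*

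*Proof.* Identify $S^3\setminus\{q=0\}$ with $J^1S^1$, with zero section $O=\{p=0\}$. Then $\Lambda_\beta$ has front $\Delta\beta\Delta$. Slide the two half twists up to the square by braid moves. A half twist can be written to begin or to end with $\sigma_i$. So the square becomes the middle of a subword $\sigma_i^4$. Enclose these two strands in a box around their midline.

The front of $\Lambda_0$ has four crossings, over the coordinate axes. Seen from outside $Q$, its middle bigon lies over $q_1,q_2>0$.

For a point $o\in O\cap Q$, the pair $(S^3\setminus o,\,O\setminus o)$ is contactomorphic to standard $\mathbb R^3$ with its $x$-axis. By scaling, a ball containing $S^3\setminus Q$ embeds in our box, with $O$ corresponding to the midline. By uniqueness of Legendrian neighbourhoods, we may assume that the embedding respects jet coordinates near $O$.

Flatten the two strands so that, in the image of the ball, they agree with a thin copy of $\Lambda_0$. Extend the embedding of the ball to an ambient contact isotopy. Finally apply $(q,p)\mapsto(q/C,Cp)$, which preserves $Q$, to restore the size of $\Lambda_0$. This proves the first claim.

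Along the strand $\zeta=h(x)$, a direct computation shows that $q_1q_2'-q_2q_1'$ is a positive multiple of
$$(1-h'^2)(\sin h+h'\sin x)+h''(\cos h+\cos x).$$
For $h=h_s^*$, both summands are nonnegative and their sum is positive. So the two strands remain $1$-jets of functions $\pm f_s$ on $S^1$.

The zeros of $f_s$ stay simple for $s<1$, since the link is embedded. Moreover $f_s$ is a positive multiple of $\sin h\cos x-h'\cos h\sin x$. Hence at $s=1$ the two zeros bounding the middle bigon merge at $x=0$. This is the contraction of the bigon, and (1) is the pinch associated with it. ∎

From now on $\Lambda$ is in this position and $L$ is a filling of $\Lambda$.

## 6. Walls

Choose a $2\pi$-periodic function $\varphi$ with $\varphi(\zeta)=\zeta/2$ for $|\zeta|\le2$, with $|\varphi|<\pi/2$ and $\varphi'\le1/2$. The transverse circles
$$\Gamma_j=\{y=0,\ \theta_j=\varphi(\zeta)\},\qquad j=1,2,$$
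contain $c$ and meet $\Lambda$ only at the ends of $c$. Near $\Gamma_1$ put
$$X=2(\theta_1-\varphi(\zeta)),\qquad Y=\frac{y}{1+y(2\varphi'-1)}.$$
The contact structure there is $\ker(d\zeta+YdX)$, and $(X,Y)=(x,y)$ for $|\zeta|\le2$.

A *wall* is a properly embedded symplectic plane $F$, equal to the cone over $\Gamma_1$ at infinity, with a tubular neighbourhood $U=F\times[-\delta,\delta]^2$ such that:

- the projection $\mathrm{pr}=(X,Y):U\to[-\delta,\delta]^2$ has symplectic fibres and is the above map at infinity;
- $L\cap U=\alpha\times[-\delta,\delta]\times\{0\}$ for a properly embedded line $\alpha\subset F$.

Let $D$ be the half of $F$ cut off by $\alpha$ that is asymptotic to $c$. Put $F_t=\mathrm{pr}^{-1}(0,t)$.

A proper oriented surface $S$ disjoint from $L$ has a linking class $\mathrm{lk}(S)\in H^1(L)$. The chain $\bigcup_{|s|\le t}F_s$ meets $L$ transversally along $\alpha$, so
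$$\mathrm{lk}(F_{-t})-\mathrm{lk}(F_t)=\alpha^\vee\qquad(t>0).\tag2$$
Here $\alpha^\vee$ is, up to a universal sign, intersection with $\alpha$ cooriented by $\partial_X$.

**Proposition 6.** *There is a wall with $\mathrm{lk}(F_t)=0$ for $t>0$. Suppose moreover that $G$ is an embedded symplectic plane, disjoint from $L$ and equal to $\{z_2=0\}$ at infinity. Then $F$ can be chosen to meet $G$ exactly once, transversally and positively.*

*Proof.* **Step 1: the sphere and the almost complex structure.** Let $W$ be the domain $\{r_2\le1,\ r_1+r_2\le3\}$ with its corner rounded. After scaling, $L$ and $G$ are conical outside a compact subset of its interior. Until Step 5 we replace them by their intersections with $W$.

The sphere $\Sigma=\partial W\cap\{q_1=0\}$ misses $Q$. It has two poles $o_\pm\in K$, where $\theta_1=\pm\pi/2$, and $\lambda|_\Sigma=r_2d\theta_2$. Its characteristic leaves are therefore the meridians $\theta_2=\text{const}$.

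The link meets $\Sigma$ in four points, *two on each of the meridians $\theta_2=0$ and $\theta_2=\pi$*. This is the purpose of Lemma 5. Let $A_0,A_1$ be the two points with $\theta_1=\pi/2$. They are the first points of $\Lambda$ on these meridians, starting from $o_+$.

Choose coordinates on $\partial W$ near $\Lambda$ in which $\lambda=dt-v\,du$ and $\Lambda=\{t=v=0\}$. Near the four points take $u=\theta_1$, $v=1-r_1$ and $t=\zeta\mp\pi/2$. Let $s\le1$ be the Liouville coordinate on a collar of $\partial W$. The covector $t\,ds+sv\,du$ defines a Weinstein neighbourhood of the collar of $L$.

Extend this to a Weinstein neighbourhood $V\subset T^*L$, disjoint from $G$, with $\omega=-d(p\,dq)$. Then $V\cap\partial W$ lies over $\partial L$, and $V\cap\Sigma$ consists of four cotangent fibres.

Give $L$ a metric of negative curvature for which $\partial L$ is convex with geodesic curvature $1$ and has unit normal $\partial_s$. To obtain one, take on each component a fixed-radius neighbourhood of a convex core in a complete hyperbolic surface, and rescale. For a disc use a point as the core. There are no closed components, by exactness and Gromov's theorem.

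In this metric no closed geodesic or geodesic loop is contractible. Each homotopy class of paths contains a unique geodesic, which is nondegenerate. A geodesic between boundary points meets $\partial L$ only at its ends, and does so transversally.

On $V\setminus L$, let $J$ send the horizontal lift of a vector $e$ to $|p|$ times the vertical lift of $e^\flat$. This is the usual cylindrical structure on the negative end of $T^*L\setminus L$.

This $J$ preserves the contact structure $\xi$ of $\partial W$. Indeed, let $e$ be the unit tangent of $\partial L$. We have $t=p(\partial_s)$ and $\nabla_e\partial_s=e$. So $dt-v\,du$ vanishes on both the horizontal lift of $e$ and the vertical lift of $e^\flat$.

Extend $J$ to a compatible structure on $W\setminus L$ that preserves $\xi$ and $TG$ and is standard near $K$. Then $\partial W$ is strictly $J$-convex. By the maximum principle and the Hopf lemma, a nonconstant holomorphic curve with boundary on $\Sigma$ has its interior in $\operatorname{int}W$, and its boundary is positively transverse to $\xi$. Thus
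$$\theta_2\text{ is strictly increasing along its boundary.}\tag3$$

**Step 2: the discs break along one geodesic.** Consider embedded holomorphic discs in $W\setminus L$ whose boundary goes once around $\Sigma\setminus\{o_\pm\}$. They have Maslov index $2$. By automatic transversality and positivity of intersections, they form a $1$-manifold, distinct discs are disjoint, and smooth limits remain embedded [El, HLS, GZ, Mc]. The small discs $\{z_1=\text{const}\}$ near the two poles are examples.

Follow the family that starts at $o_+$. Its boundaries are graphs over the circle of meridians, and they move monotonically away from $o_+$. They avoid $\Lambda$, so they cross the meridian of $A_i$ before $A_i$. They are also disjoint from the small discs at $o_-$.

Let $u_k$ be a sequence tending to the other end of this family. No subsequence converges to a smooth disc in $W\setminus L$. The areas $\int r_2\,d\theta_2$ are at most $2\pi$.

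By SFT compactness with boundary [BEHWZ, Ab2], a subsequence converges to a holomorphic building. The boundary condition is cylindrical Lagrangian in the negative end and totally real on the remaining compact set. The boundary of $L$ causes no difficulty. One can close up $L$ by attaching Weinstein handles outside $W$ and extend the metric and $J$ generically; our curves remain in $W$.

Call the nonconstant components in $W\setminus L$ the *main components*. Since $L$ is exact, $\omega$ has a primitive equal to $-p\,dq$ near $L$. By Stokes' theorem, every main component has boundary on $\Sigma$.

By (3), the limit of the curves $\partial u_k$ is again a graph over the circle of meridians. It crosses the meridian of $A_i$ only once, at or before $A_i$. Hence it misses the other two points of $\Lambda\cap\Sigma$, and it visits each $A_i$ at most once. It is a simple curve, so there is no disc bubbling. Some main component must therefore have a puncture.

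The domain of the building is a degenerate disc. So each puncture of a main component cuts off a part of the building. That part must contain another main component. Otherwise it would project to a null-homotopy in $L$ of a closed geodesic or a geodesic loop.

The part cut off by an interior puncture has no boundary, so there are no interior punctures. It also follows that there are at least two main components. But the limit boundary has at most two arcs. So there are exactly two main components $H,H'$, and each is a disc with one boundary puncture.

They are asymptotic to geodesics between $A_0$ and $A_1$. The rest of the building gives a homotopy between these geodesics, so they are the two orientations of one geodesic $\alpha$.

The curves $H,H'$ are simple by (3). They are embedded and disjoint, since singularities or intersections would persist in $u_k$ [Mc]. Together they meet $G$ once, transversally and positively, because each $u_k$ does.

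For small $\eta$ and large $k$, the set $Z_k=u_k\cap\{|p|\le\eta\}$ is an embedded strip. Its long sides are close to the two chords over $\alpha$. Its short sides lie in the fibres over $A_0$ and $A_1$.

**Step 3: $\alpha$ is embedded.** Otherwise two lifts of $\alpha$ to the universal cover cross exactly once, transversally. Their tangent line bundles, regarded as surfaces in the cotangent bundle, then meet in exactly one point, transversally.

The boundary of the corresponding lift of $Z_k$ is homotopic to the boundary of this line bundle, within a small neighbourhood of the two chords and the two end fibres. These neighbourhoods are disjoint for the two lifts. So the two lifts of $Z_k$ have intersection number $\pm1$. This contradicts the embeddedness of $u_k$.

The ends of $H$ and $H'$ converge exponentially to the trivial strips over the two chords [Ab1]. Cut them off deep in the end so that they equal these strips. The change is $C^1$-small in the cylindrical metric, so the surfaces remain embedded and symplectic, and (3) still holds.

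Then $F=H\cup\alpha\cup H'$ is a smooth symplectic disc. Near $\alpha$ it is the tangent line bundle of $\alpha$. It meets $L$ cleanly along $\alpha$ and nowhere else.

**Step 4: the framing.** The short sides of $Z_k$ pass $A_0$ and $A_1$ on the side of $o_+$. These two sides determine the same coorientation of $\alpha$. Otherwise the lift of $\partial Z_k$ to the universal cover would wind once around the zero section, which is impossible because $Z_k$ misses $L$.

So there is a nowhere zero normal field $n$ of $F$ along $\partial F\cup\alpha$ with the following properties. On $\partial F$ it points along the meridians towards $o_+$. On $\alpha$ it is vertical and conormal to $\alpha$. Extend $n$ generically over $F$, and let $F^n$ be the resulting push-off, which misses $L$.

Outside $\{|p|\le\eta\}$ the discs $F^n$ and $u_k$ are close. Inside it they are strips with homotopic boundaries in the aspherical space $V\setminus L$. Hence $F^n$ is homotopic to $u_k$ in $W\setminus L$. During this homotopy the boundary stays in the disc obtained from $\Sigma$ by deleting the meridian segments from $A_0$ and $A_1$ to $o_-$.

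The disc $u_k$ shrinks to $o_+$ under the same constraints. So the sphere formed by $F^n$ and the cap of $\Sigma$ around $o_+$ is null-homotopic in $W\setminus L$.

This gives $\mathrm{lk}(F^n)=0$. It also shows that $F^n$ has intersection number zero with each half of $F$. These numbers count the zeros of the extension of $n$ on the two halves, so the extension can be chosen without zeros.

**Step 5: the end.** Move $\partial F$ to the circle $\{\theta_1=\pi/2,\ y=0\}$ through graphs in $\Sigma$ that pass through $A_0$ and $A_1$. Then move it to $\Gamma_1$ through the circles
$$\theta_1=(1-s)\pi/2+s\varphi(\zeta),\qquad y=0 .$$
All these circles are transverse, miss $K$, and meet $\Lambda$ in exactly two points. The field $n$ is carried to $\partial_y$ and is never tangent to $\Lambda$.

Performed slowly in $\log r$, this isotopy traces a symplectic cylinder that meets the cone over $\Lambda$ cleanly in two arcs. Attach it to $F$ and smooth the join, keeping the outward direction tangent to $L$ at $A_0$ and $A_1$. Choose a tubular neighbourhood adapted to this clean intersection, with $\partial_Y=n$ and with $\partial_X$ tangent to $L$ along $\alpha$. For small $\delta$ this is the required wall. ∎

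## 7. A wall contributes to the augmentation

**Lemma 7.** *For any wall, the coefficient of the class $[\alpha]$ in $\mathrm{aug}_L(b)$ is odd.*

*Proof.* Contracting $b$ is a planar isotopy of the Lagrangian diagram of $\Lambda_\beta$, so it does not change $\mathrm{aug}_L(b)$.

Fix a contact form on $S^3$ equal to $d\zeta+YdX$ near $\Gamma_1$. Fix also a path of contact forms joining it to the one used to define the augmentation. Attach to $L$ the trace of $h_s^*$, up to a value of $s$ close to $1$. For every form in the path, $b$ is then nondegenerate and shorter than every other chord and every closed orbit.

Discs with their puncture at $b$ therefore cannot break, and they cannot bubble because $L$ is exact. By the usual cobordism argument, we may compute the mod $2$ count in each class using our form and any admissible almost complex structure for which the discs in that class are regular.

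Choose the structure so that $\mathrm{pr}$ is holomorphic near $F$. Since profiles are even, the extended filling still misses $F_t$ for $t\ne0$. It meets $F$ cleanly in a line, which bounds a holomorphic disc $D\subset F$ asymptotic to $b$, with boundary class $[\alpha]$.

Let $w$ be any holomorphic disc in this class. For small $t\ne0$ we have $w\cdot F_t=D\cdot F_t=0$. By positivity of intersections, $w$ misses $F_t$.

Near the puncture, $\mathrm{pr}\circ w$ is a holomorphic map tending to $0$, with boundary on the lines $Y=\pm2sX$. If it is nonconstant, it covers the corner of a quadrant with positive Reeb sign. The chord is a local minimum of the difference in height, so the positive quadrants are the two that contain the $Y$-axis. Then $w$ would meet some $F_t$. Hence $\mathrm{pr}\circ w=0$ near the puncture, and $w=D$ by unique continuation.

It remains to check that $D$ is regular. Its normal operator is the standard $\bar\partial$-operator on the $(X,Y)$-plane. The boundary lines run from one of the lines $Y=\pm2sX$ to the other without ever being vertical. Their total rotation is the angle of the positive quadrant minus $\pi$. This is a rank one Riemann–Hilbert problem of Maslov index $-1$, which has neither kernel nor cokernel. So $D$ is regular and rigid, and the count is $1$. ∎

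## 8. Proof of Theorem 2

Assume $T(L)\subset\{b\ne0\}$. Then $\mathrm{aug}_L(b)$ vanishes nowhere on a complex torus, so it is a single monomial.

### 8.1 Two planes with opposite linking

The exchange $z_1\leftrightarrow z_2$ preserves $\Lambda_0$, $Q$ and $c$, and sends $(x,y)$ to $(-x,-y)$. So Proposition 6 also gives a wall $F'$ asymptotic to $\Gamma_2$, with line $\alpha'$ and half $D'$. Label its fibres $F'_t$ by the value of $y$ along $c$. Then $\mathrm{lk}(F'_t)=0$ for $t<0$. By (2), $\mathrm{lk}(F'_t)=-\alpha'^\vee$ for $t>0$.

Take $F'_t$ with $t>0$. Far out in its end, move its boundary circle slowly to $K$, by increasing $y$ to $1$ while keeping $\theta_2=\varphi(\zeta)$. These circles are transverse, since $1+y(1-2\varphi')>0$. They miss $\Lambda$ and $\Gamma_2$. We obtain a symplectic plane $G$, disjoint from $L\cup F'$ and equal to $\{z_2=0\}$ at infinity.

Apply Proposition 6 with this $G$ to obtain a wall $F$. By Lemma 7, both $[\alpha]$ and $[\alpha']$ occur in the monomial $\mathrm{aug}_L(b)$. Hence $[\alpha]=[\alpha']$. This has two consequences.

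First, by (2),
$$\mathrm{lk}(F_t)+\mathrm{lk}(F_{-t})+\mathrm{lk}(G)=0.\tag4$$
Second, $D$ and $D'$ agree at infinity and their boundaries are homologous in $L$. So $G\cdot D=G\cdot D'=0$. Since $G$ meets $F$ only once, $G$ is disjoint from $D$.

### 8.2 A product neighbourhood

Let $E\subset F$ be a half-plane that contains $D$ in its interior, misses $G$, and equals $\{|\zeta|\le2\}$ at infinity. We may choose the tubular neighbourhood so that on $B=E\times[-\delta,\delta]^2$,
$$\omega=\omega|_F+d(\rho Y)\wedge dX ,$$
where $\rho:E\to(0,\infty)$ equals $r$ at infinity.

To see this, take the normal frame symplectically orthogonal to $F$, with $\partial_X$ tangent to $L$ along $\alpha$. The two forms then agree along $E$ and at infinity, and both vanish on $L$. Fibrewise contraction preserves $L$, so the resulting primitive of their difference vanishes on $L$. Moser's flow therefore preserves $L$.

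Shrink $\delta<1$ so that $B$ misses $G$ and the fibres of $\mathrm{pr}$ are positively transverse to $G$. Choose a thin tube around $G$, fibred by symplectic planes and scale invariant at infinity. We require that it miss $L\cup B$, that it lie in $\{y>3/4\}$ at infinity, and that its fibres be positively transverse to those of $\mathrm{pr}$.

With $\delta$ now fixed, choose $\varepsilon\ll\delta^2$. Attach to $L$ the trace of the contraction to a profile $h$ that equals $\varepsilon$ on $|x|\le\delta$. This is the trace of a Legendrian isotopy, so it suffices to prove the theorem for the new filling, which we still call $L$. All the properties above persist. Within $U$, only the line $\alpha\subset E$ changes, and its ends become $\zeta=\pm\varepsilon$.

Fix a function $\kappa(r)$ with $\kappa(1)<0$, with $\kappa'>0$ on $[1,3)$, and with $\kappa=1$ on $[3,\infty)$. In the strip $\Pi=\{r\ge1,\ |\zeta|\le1\}$, let $\alpha_0$ be the curve $\zeta=\pm\partial_r(\varepsilon r\kappa^{3/2})$.

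There is an area-preserving embedding $\Pi\to E$ that is the identity at infinity and takes $\alpha_0$ to $\alpha$. Indeed, $\int_\alpha\lambda=0=\int_{\alpha_0}r\,d\zeta$, so the regions enclosed by the two curves have equal area when truncated at large $r$. Outside these regions there is enough room, because the end of $E$ is wider than that of $\Pi$. We regard $\Pi$ as a subset of $E$, with its own coordinates $(r,\zeta)$.

### 8.3 Inflation

Let $g=g_1(X)g_2(Y)$. Here $g_1\ge0$ is supported in $|X|<\delta$ and equals $1$ on $|X|\le\delta/2$. The function $g_2$ is odd and nondecreasing, vanishes near $0$, and equals $1$ for $Y\ge\delta/2$. Put
$$\tau_F=\partial_Yg\;dY\wedge dX,$$
extended by zero outside $U$. Let $\tau_G$ be the pullback to the tube around $G$ of a nonnegative bump $2$-form on the base disc, with total mass $\int g_1$.

The closed form $\tau=\tau_F+\tau_G$ vanishes near $L$ and is pulled back from $S^3$ at infinity. We have
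$$\tau_F^2=\tau_G^2=0,\qquad \omega\wedge\tau_F\ge0,\qquad\omega\wedge\tau_G\ge0,\qquad \tau_F\wedge\tau_G\ge0 .$$
So $\omega+t\tau$ is symplectic for all $t\ge0$.

By (4), the class of $\tau$ in $H^2(\mathbb C^2,L)$ is zero. The set $L\cup B$ deformation retracts onto $L$. Hence $\tau$ has a primitive $\nu$ that vanishes near $L$ and equals $g\,dX$ on $B$. By integrating along rays, we can also arrange that $\nu$ is pulled back from $S^3$ at infinity.

Choose $R$ so large that all of the above is standard for $r\ge R$. Put $\chi=m(r/CR)$, using the ambient function $r$ and a constant $C\geq1$. Define
$$\lambda_t=\lambda+t\chi\nu,\qquad 0\le t\le R .$$
For $r\le CR$ we have $d\lambda_t=\omega+t\tau$. For $r\ge CR$, in the cylindrical metric, $\omega$ has size comparable to $r$ and $d\lambda_t-\omega=O(r/C)$. So for large $C$, every $d\lambda_t$ is symplectic.

Moreover $\lambda_t=\lambda$ near $L$ and at infinity. Moser's argument turns this deformation into a compactly supported path of fillings in $(\mathbb C^2,\omega)$. Such a path is induced by a Hamiltonian isotopy.

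On $\Pi\times[-\delta,\delta]^2$ we have
$$d\lambda_R=dr\wedge d\zeta+dP\wedge dX,\qquad P=\rho Y+R\chi g .$$
The function $P$ is strictly increasing in $Y$ and vanishes exactly at $Y=0$. For $|X|\le\delta/2$ its range is $|P|\le\delta\rho+R\chi$. This range contains $|P|\le\delta r$, because $\chi=1$ for $r\le R$ and $\rho=r$ for $r\ge R$.

Consider the truncated cone
$$\Omega=\{r\ge1,\ |\zeta|\le1,\ |x|\le\delta/2,\ |y|\le\delta\}\subset\mathbb C^2 .$$
Set $x=X$ and $ry=P$, and apply Moser's isotopy. We conclude that, after a Hamiltonian isotopy of $L$, there is a symplectic embedding $j:\Omega\to(\mathbb C^2,\omega)$ which is the inclusion at infinity, and for which $j^{-1}(L)$ is generated by $\varepsilon r\kappa^{3/2}$.

Let $S_s$ be the dilation that multiplies $r$ by $s$. For $s\ge1$ it maps $\Omega$ into itself. The symplectic embeddings $S_s^{-1}jS_s$ connect $j$ to the inclusion, and they are all standard outside one compact set. Since $\Omega$ is contractible and has one end, this path extends to a compactly supported Hamiltonian isotopy of $\mathbb C^2$.

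We may therefore assume that $L\cap\Omega$ is itself generated by $\varepsilon r\kappa(r)^{3/2}$.

### 8.4 Pulling out the saddle

Take $\mu$ as in (1), supported in $|x|<\delta/2$, with $|\mu'|=O(1/\delta)$. For $t\ge1/2$, replace $L\cap\Omega$ by the Lagrangian generated by
$$\Phi_t=\varepsilon r\,k_t^{3/2},\qquad k_t=\kappa(r)-\mu(x)\,m(r/t).$$
At $t=1/2$ this is $L$. We check that it is a path of fillings.

*It stays inside $\Omega$.* Uniformly in $t$, we have $|\zeta|=O(\varepsilon)$ and $|y|=O(\varepsilon/\delta)$, with absolute constants. We chose $\varepsilon\ll\delta^2$. Nothing changes near $|x|=\delta/2$, near $r=1$, or at infinity.

*It is smooth.* Both terms of $\partial_rk_t=\kappa'-\mu m'/t$ are nonnegative. So at a critical zero of $k_t$ we would have $\kappa=1$, $\mu m=1$ and $m'=0$. This forces $m=1$ and $\mu=1$. But then $\partial_xk_t=-\mu'\ne0$, a contradiction.

*It is embedded and exact.* We have $\partial_r\Phi_t>0$ where $k_t>0$. The primitive $r\zeta\mp\Phi_t$ changes only on a compact set.

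Now take $t$ so large that the original $L$ is conical for $r\ge t/2$ and $\kappa=1$ there. The new filling is conical, with zero primitive, for $t/2\le r\le t$. For $r\ge t$ it is a rescaled copy of the saddle (1). By Lemma 5, its part in $\{r\le t\}$ is a filling of $\Lambda_{\beta'}$.

So $L$ is Hamiltonian isotopic to a filling of $\Lambda_{\beta'}$ followed by the saddle. This proves Theorem 2, and with it Corollary 3 and Theorem 1. ∎
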